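# The Kernel Unipotent Conjecture holds exactly for n ≤ 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be the maximal pro-$p$ Galois group of a field containing a primitive $p$-th root of unity. Mináč and Tân conjectured that the $n$-th Zassenhaus subgroup of $G$ is the intersection of the kernels of all representations $G\to\mathbb U_n(\mathbb F_p)$. This was known for $n\le 3$. For every prime $p$, we prove it for $n=4$ and disprove it for every $n\ge5$. It already fails for $\mathbb C(x,y)$.

## 1. Introduction

Fix a prime $p$. All homomorphisms of profinite groups are continuous. The Zassenhaus filtration of a pro-$p$ group $G$ is
$$G_{(1)}=G,\qquad G_{(n)}=G_{(\lceil n/p\rceil)}^p\prod_{i+j=n}[G_{(i)},G_{(j)}].$$
Let $\mathbb U_n$ be the group of upper unitriangular $n\times n$ matrices over $\mathbb F_p$. Every homomorphism $G\to\mathbb U_n$ kills $G_{(n)}$. The group $G$ has the *kernel $n$-unipotent property* if
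$$G_{(n)}=\bigcap_{\rho\colon G\to\mathbb U_n}\ker\rho .$$
Write $G_F(p)$ for the maximal pro-$p$ quotient of the absolute Galois group $G_F$, and $\zeta_p$ for a primitive $p$-th root of unity.

**Kernel Unipotent Conjecture** (Mináč–Tân, 2013; [MT1], [MT2, Conjecture 1.3]). *If $\zeta_p\in F$, then $G_F(p)$ has the kernel $n$-unipotent property for all $n\geq 3$.*

### Previous results

The property was known in the following cases (see [MT2] and the recent account in [MTT]):

- $n=3$ and all such fields, by Villegas, Mináč–Spira [MS] and Efrat–Mináč [EMi];
- all $n$ for free pro-$p$ groups, by Efrat [E1];
- all $n$ for odd rigid fields and Demushkin groups of rank 2, and $n=4$ for Demushkin groups, by Mináč–Tân.

Pro-$p$ groups without the property were constructed in the appendix of [MT2], but they give no counterexample to the conjecture. To my knowledge, the conjecture had not been decided for any pair $(p,n)$ with $n\ge4$.

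### New results

We decide all these pairs. In the following theorems $p$ is any prime.

**Theorem A.** *For every field $F$ containing $\zeta_p$, the group $G_F(p)$ has the kernel $4$-unipotent property.*

**Theorem B.** *Let $F\ni\zeta_p$ have a valuation whose residue field $k$ has characteristic $p$ and satisfies $[k:k^p]\ge p^2$. Then $G_F(p)$ fails the kernel $n$-unipotent property for every $n\ge5$.*

Theorem B applies to every $F\ni\zeta_p$ that is finitely generated of transcendence degree $d\geq2$ over a field $K$ of characteristic $0$. Indeed, extend the $p$-adic valuation to $K$, take the Gauss extension to $K(t_1,\dots,t_d)$, and extend it to $F$. Finite extensions do not change $[k:k^p]$. In particular, $\mathbb C(x,y)$ and $\mathbb Q(\zeta_p)(x,y)$ are counterexamples.

Assuming that the Galois group is finitely generated does not repair the conjecture.

**Theorem C.** *The free pro-$p$ product $\mathbb Z_p^3\amalg\mathbb Z_p$ is of the form $G_F(p)$ with $\zeta_p\in F$. It fails the kernel $n$-unipotent property for every $n\ge p^2+p+3$.*

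### Method and credit

The starting point is the idea of Efrat's paper [E2]. One pairs iterated commutators with corner entries of unitriangular representations, computes the pairing on words through the Magnus expansion, and certifies nonvanishing by a Lyndon word.

For Theorem B we take the letters to be logarithmic derivatives on $k$. The resulting invariant is a differential analogue of Goncharov's obstruction to expressing weight-four multiple polylogarithms by classical ones [Go].

For Theorem A the same pairing reduces the problem to finding the linear syzygies among the Steinberg relations. We show that they are spanned by trilogarithm symbols. We use the semilocal simplices of Suslin–Voevodsky [SV] (see also [Ga]), and we prove a mod $p$ form of Rudenko's homotopy invariance theorem [Ru], following his use of the degree filtration. His theorem and the related results of [Bo] and [KRS] have rational coefficients, so they do not apply here.

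### Results used

Fix $\zeta_p$, and write $H^n(R)=H^n_{\text{ét}}(R,\mathbb F_p)$ and $V(R)=R^\times/R^{\times p}$. We write $V(R)$ additively and denote the class of $a$ by $(a)$. For a field, $V(F)=H^1(F)=\operatorname{Hom}(G_F(p),\mathbb F_p)$. Below, $F$ contains $\zeta_p$.

**(F1)** For $n\ge1$, the map $K_n^M(R)/p\to H^n(R)$ is an isomorphism if $R=F$ (Merkurjev–Suslin, Rost, Voevodsky [Vo]). It is also an isomorphism if $F$ is infinite and $R$ is any semilocal $F$-algebra (Kerz [Ke, §7]).

**(F2)** $G_F(p)$ has the kernel $3$-unipotent property [MS, EMi].

**(F3)** If $a,b,c\in H^1(F)$ and $a\cup b=b\cup c=0$, then some homomorphism $G_F(p)\to\mathbb U_4$ has superdiagonal $(a,b,c)$. This is the vanishing of triple Massey products (Hopkins–Wickelgren, Matzri, Efrat–Matzri, Mináč–Tân; see [EMa, MT3]).

**(F4)** Let $F$ be infinite. Let $\mathfrak p(F)$ be the abelian group with generators $[x]$, $x\in F\setminus\{0,1\}$, and the five-term relations
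$$[x]-[y]+\Big[\frac yx\Big]-\Big[\frac{y(1-x)}{x(1-y)}\Big]+\Big[\frac{1-x}{1-y}\Big]=0\qquad(x\ne y).$$
The map $\delta[x]=x\otimes(1-x)$ gives an exact sequence
$$0\to B(F)\to\mathfrak p(F)\xrightarrow{\ \delta\ }(F^\times\otimes F^\times)/\langle a\otimes b+b\otimes a\rangle\to K_2(F)\to0,$$
and $B(F)\to B(F(t))$ is an isomorphism [S2]. Every element of $K_2(F)$ killed by $p$ is the image of some $\zeta_p\otimes c$ [S1].

## 2. The commutator pairing, and Theorem C

A *filtered representation of length $n$* is a representation $\rho$ on a finite $\mathbb F_p$-space $M$, with an invariant filtration $M=M_0\supset\dots\supset M_n=0$, such that the action on $\operatorname{gr}M$ is trivial. Its image is a $p$-group, and it kills the $n$-th Zassenhaus subgroup. Homomorphisms to $\mathbb U_n$ are the case where all graded pieces have dimension one.

Let $\operatorname{End}^j$ denote the endomorphisms of degree $j$ of $\operatorname{gr}M$. The *symbol* of $\rho$ is the homomorphism
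$$\theta\colon G\to\operatorname{End}^1,\qquad\theta(g)=\operatorname{gr}(\rho(g)-1).$$
We regard it as an element of $H^1(G)\otimes\operatorname{End}^1$.

The group commutator of $1+X$ and $1+Y$ is $1+[X,Y]$ up to higher terms. This gives the following rule.

**Commutator rule.** *Let $\rho$ have length $n\ge2$, and let $\gamma$ be an iterated commutator of $g_1,\dots,g_{n-1}$. Then $\rho(\gamma)-1\in\operatorname{Hom}(M/M_1,M_{n-1})$ is the corresponding Lie bracket of the $\theta(g_i)$. The map $\gamma\mapsto\rho(\gamma)-1$ is additive on products of such commutators.*

**Proof of Theorem C.** Let $g_1,g_2,g_3$ and $h$ generate the two factors of $G=\mathbb Z_p^3\amalg\mathbb Z_p$. This is the right-angled Artin pro-$p$ group of a triangle together with an isolated vertex. The graph has no induced square and no induced path on four vertices, so $G$ is a Galois group of the required form by [SZ].

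There are $p^2+p+1$ nonzero linear forms in $\mathbb F_p[T_1,T_2,T_3]$ up to scalars. Choose a homogeneous polynomial $f\ne0$ of degree $n-2$ divisible by all of them. Then $f(sa-tb)=0$ in $\mathbb F_p[s,t]$ for all $a,b\in\mathbb F_p^3$.

By the commutator rule there is $\gamma\in G$ such that, in every filtered representation of length $n$,
$$\rho(\gamma)-1=f\big(\operatorname{ad}\theta(g_1),\operatorname{ad}\theta(g_2),\operatorname{ad}\theta(g_3)\big)\,\theta(h).$$

First take $M=\mathbb F_pe\oplus\mathbb F_p[T_1,T_2,T_3]/(\deg>n-2)$, with $e$ in degree $0$ and forms of degree $j$ in degree $j+1$. Let $g_i$ fix $e$ and multiply polynomials by $1+T_i$. Let $h$ fix the polynomials and send $e$ to $e+1$. Then $(\rho(\gamma)-1)e=f\ne0$, so $\gamma\notin G_{(n)}$.

Now let $\rho\colon G\to\mathbb U_n$. Let $v_j\in\mathbb F_p^3$ collect the $(j,j+1)$-entries of the three matrices $\theta(g_i)$. These matrices commute, so $v_j\wedge v_{j+1}=0$.

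The contribution of the $(j,j+1)$-entry of $\theta(h)$ to $\rho(\gamma)_{1n}$ is multilinear in the $v_i$ with $i\neq j$. It vanishes if one of them is zero. Otherwise the $v_i$ with $i<j$ are multiples of one vector $a$, and those with $i>j$ are multiples of one vector $b$. The contribution is then a multiple of the coefficient of $s^{j-1}t^{n-1-j}$ in $f(sa-tb)=0$. Hence $\rho(\gamma)=1$. ∎

## 3. Proof of Theorem B

### 3.1. A differential invariant

Let $F$ be as in Theorem B, with valuation ring $O$. It has characteristic $0$. Put $V=V(F)$ and $G=G_F(p)$.

Choose $x,y\in O^\times$ whose residues, also written $x,y$, are distinct members of a $p$-basis of $k$. The residues are algebraically independent over $\mathbb F_p$, so the lifts are algebraically independent over $\mathbb Q$. The $p$-basis gives commuting derivations $\partial_x,\partial_y$ of $k$.

The value group is torsion-free, so $O^\times/O^{\times p}$ embeds in $V$. Extend reduction to a linear map $s\colon V\to k^\times/k^{\times p}$. Define linear maps $u,w\colon V\to k$ by
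$$u(a)=\frac{\partial_xs(a)}{s(a)},\qquad w(a)=\frac{\partial_ys(a)}{s(a)}.$$
They kill $(-1)$ and satisfy $\partial_yu=\partial_xw$.

For $a\in F\setminus\{0,1\}$, one of the following holds:

- $s(a)$ or $s(1-a)$ is trivial;
- $s(1-a)=s(-a)$;
- $a$ and $1-a$ are units, with residues summing to $1$.

In each case $u(a)w(1-a)=w(a)u(1-a)$. By (F1), the bilinear form $u(a)w(b)-w(a)u(b)$ therefore factors through the cup product $V\otimes V\to H^2(F)$.

For a filtered representation of $G$ with symbol $\theta$, put
$$\Omega_x=(u\otimes1)\theta,\qquad\Omega_y=(w\otimes1)\theta\qquad\text{in }k\otimes\operatorname{End}^1 .$$
Split the filtration linearly and write $\rho=1+\theta+\theta_2+\cdots$. Then $\theta_2(gh)=\theta_2(g)+\theta_2(h)+\theta(g)\theta(h)$. Thus $\theta\cup\theta=0$ in $H^2(F)\otimes\operatorname{End}^2$, and we obtain
$$\partial_y\Omega_x=\partial_x\Omega_y,\qquad[\Omega_x,\Omega_y]=0.\tag{1}$$
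Define $\Theta_m(\rho)\in k\otimes\operatorname{End}^m$ for $m\ge4$ by
$$\Theta_4=\big[[\Omega_x,\partial_x\Omega_x],[\Omega_y,\partial_y\Omega_y]\big],\qquad\Theta_{m+1}=[\Theta_m,\partial_x\Omega_x].$$

**Lemma 1.** *If $\rho\colon G\to\mathbb U_n$, then $\Theta_m(\rho)=0$ for all $m\geq4$.*

*Proof.* It suffices to treat $m=4$. Let $u_j,w_j$ be the superdiagonal entries of $\Omega_x,\Omega_y$. By (1), $\partial_yu_j=\partial_xw_j$ and $u_jw_{j+1}=w_ju_{j+1}$. The $(i,i+4)$-entry of $\Theta_4$ is $\alpha_i\beta_{i+2}-\beta_i\alpha_{i+2}$, where
$$\alpha_j=u_j\partial_xu_{j+1}-u_{j+1}\partial_xu_j,\qquad\beta_j=w_j\partial_yw_{j+1}-w_{j+1}\partial_yw_j .$$
This entry vanishes if one of the four vectors $(u_j,w_j)$, $i\le j\le i+3$, is zero. Otherwise all four are proportional. If their first coordinates vanish, then $\alpha_i=\alpha_{i+2}=0$.

In the remaining case $w_j=hu_j$ for a single $h\in k$. Then
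$$\partial_yw_j=(\partial_yh)u_j+h\,\partial_x(hu_j)=(\partial_yh+h\partial_xh)u_j+h^2\partial_xu_j .$$
Hence $\beta_j=h^3\alpha_j$ for $j=i,i+2$, and the entry is again zero. ∎

### 3.2. A Magnus representation with nonzero invariant

**Lemma 2.** *For each $n\ge5$ there is a filtered representation $\rho_0$ of $G$ of length $n$ with $\Theta_{n-1}(\rho_0)\ne0$.*

*Proof.* **Construction.** We use the Galois action on paths in a punctured line, familiar from work of Ihara and Deligne.

Put $E=\mathbb Q(\zeta_p)(y)$ and $(a_0,a_1,a_2)=(0,1,y)$. Consider the maximal pro-$p$ extension of $\bar E(x)$ unramified outside $x=a_0,a_1,a_2,\infty$. Let $N$ and $\Pi$ be its Galois groups over $\bar E(x)$ and $E(x)$ respectively. By Riemann's existence theorem, $N$ is free pro-$p$ on generators $n_0,n_1,n_2$ dual to the Kummer classes $(x-a_i)$.

A decomposition group $D\cong G_E$ at the unramified rational point $x=y^2$ gives $\Pi=N\rtimes D$. The three Kummer characters extend to $\Pi$, so $D$ acts trivially on $N/N_{(2)}$.

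The Magnus expansion $n_i\mapsto1+X_i$ identifies $\mathbb F_p[[N]]$ with $\mathbb F_p\langle\langle X_0,X_1,X_2\rangle\rangle$. Let $I$ be the augmentation ideal. Let $N$ act on $M=\mathbb F_p[[N]]/I^n$ by left multiplication, and let $D$ act by conjugation. This is a filtered representation of $\Pi$ of length $n$. Its pullback along $G_F\to\Pi$ defines $\rho_0$.

Identify
$$\mathcal A=k\otimes\operatorname{gr}M=k\langle X_0,X_1,X_2\rangle/(\deg\ge n)$$
with its algebra of left multiplications.

**The symbol.** Restriction to $N$ shows that the symbol over $E(x)$ is
$$\theta=\sum_i(x-a_i)\otimes X_i+\theta',\qquad\theta'\in V(E)\otimes\operatorname{End}^1 .$$
The tame symbol of $\theta\cup\theta=0$ at $x=a_i$ gives
$$\Big[X_i,\ \theta'+\sum_{j\ne i}(a_i-a_j)\otimes X_j\Big]+(-1)\otimes X_i^2=0.\tag{2}$$
Since $D$ fixes $1\in M$, we also have $\theta'\cdot1=-\sum_i(y^2-a_i)\otimes X_i$.

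The elements $a_i-a_j$ $(i\ne j)$ and $y^2-a_i$ are units with residues in $\mathbb F_p(y)$, so $u$ kills them. Thus $u(\theta')$ commutes with every $X_i$ and kills $1$. It is therefore zero, and
$$\Omega_x=\xi:=\frac{X_0}{x}+\frac{X_1}{x-1}+\frac{X_2}{x-y},\qquad\Omega_y=\frac{X_2}{y-x}+w(\theta').$$
Applying $w$ to (2) shows that $[\Omega_y,X_i]\in\mathcal A$ for all $i$, and that
$$[\Omega_y,X_2]=[X_2,\eta],\qquad\eta:=\frac{X_0}y+\frac{X_1}{y-1}.$$
Consequently $q=\operatorname{ad}\Omega_y$ and $q'=\operatorname{ad}\partial_y\Omega_y$ are $k$-linear derivations of $\mathcal A$.

**The invariant.** Put $b=\partial_x\xi$ and $c=\partial_y\xi=X_2/(x-y)^2$. Equation (1), its derivatives, and the last display give
$$q\xi=0,\qquad qb=[\xi,c],\qquad qc=[c,\eta],\qquad q'\xi=-qc.$$
Both $(\xi,b,c)$ and $(\xi,\eta,c)$ are bases of the degree-one part of $\mathcal A$. Indeed, modulo $X_2$ the relevant determinants are
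$$\frac{-1}{x^2(x-1)^2}\qquad\text{and}\qquad\frac{x-y}{xy(x-1)(y-1)}.$$
So the coefficient $\mu$ of $b$ in $\eta$, in the first basis, is nonzero.

Let $J$ be the two-sided ideal generated by $\xi$. Then $qJ\subset J$ and $qb\in J$. Modulo $J$,
$$qc\equiv\mu[c,b],\qquad q^2c\equiv\mu^2[[c,b],b].$$
Since $q[\xi,b]=[\xi,[\xi,c]]\in J^2$, we have $q'q[\xi,b]\in J$. Also $q'[\xi,b]\equiv-[qc,b]$. Therefore
$$\Theta_4=(q'q-qq')[\xi,b]\equiv[q^2c,b]\equiv\mu^2[[[c,b],b],b]\pmod J.$$
It follows that $\Theta_{n-1}\equiv\mu^2[\dots[c,b],\dots,b]$, with $n-2$ copies of $b$. The algebra $\mathcal A/J$ is the truncated free algebra on $c,b$. The Lyndon word $cb^{n-2}$ has length $n-1$ and occurs with coefficient $\mu^2\ne0$. ∎

### 3.3. Conclusion

Put $m=n-1$, and let $\rho_1,\dots,\rho_r\colon G\to\mathbb U_n$ be given. Choose a basis $e_1,\dots,e_d$ of a subspace of $V$ containing all matrix coefficients of the symbols of $\rho_0,\dots,\rho_r$. Choose $g_i\in G$ with $e_j(g_i)=\delta_{ij}$.

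Each of these symbols equals $\sum_ie_i\otimes\theta(g_i)$. Expanding the definition of $\Theta_m$ gives
$$\Theta_m=\sum_{\mathbf i}c_{\mathbf i}\otimes\mathcal L\big(\theta(g_{i_1}),\dots,\theta(g_{i_m})\big).$$
Here $\mathcal L$ is a fixed bracketing, and the coefficients $c_{\mathbf i}\in k$ are the same for all the $\rho_j$.

By Lemma 2 there is a linear map $\ell\colon k\to\mathbb F_p$ with $(\ell\otimes1)\Theta_m(\rho_0)\ne0$. Let $\gamma$ be the product of the group commutators $\mathcal L(g_{i_1},\dots,g_{i_m})$, raised to integer lifts of the $\ell(c_{\mathbf i})$. The commutator rule gives
$$\rho_j(\gamma)-1=(\ell\otimes1)\Theta_m(\rho_j).$$
Thus $\rho_0(\gamma)\ne1$, while $\rho_j(\gamma)=1$ for $j\ge1$ by Lemma 1.

The set $G\setminus\ker\rho_0$ is compact, and we have shown that it meets every finite intersection of kernels of homomorphisms to $\mathbb U_n$. It therefore meets the intersection of all of them. Since $\rho_0$ kills $G_{(n)}$, Theorem B follows. ∎

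## 4. Reduction of Theorem A to syzygies

For a semilocal ring $R$, let $\Lambda^*(R)$ be the tensor algebra of $V(R)$ modulo the relations $(a)(-a)=0$. Elements of degree one anticommute. Put $\varepsilon=(-1)$. For odd $p$ we have $\varepsilon=0$, and $\Lambda^*$ is the exterior algebra. For $p=2$ it is $\operatorname{Sym}(V)/(v^2+\varepsilon v)$.

When $x$ and $1-x$ are units, put $\{x\}=(x)(1-x)\in\Lambda^2(R)$. Define

- $L(R)\subset\Lambda^2(R)$ as the span of the $\{x\}$;
- $Z(R)$ as the kernel of multiplication $L(R)\otimes V(R)\to\Lambda^3(R)$;
- $Y(R)\subset Z(R)$ as the span of the elements $\{x\}\otimes(-x)$.

Over a field, the $\{x\}$ satisfy the five-term relations and $\{1/x\}=\{1-x\}=-\{x\}$.

**Theorem D.** *If $F$ is an infinite field containing $\zeta_p$, then $Z(F)=Y(F)$.*

We prove this in §§5–6.

**Proof that Theorem D implies Theorem A.** Put $G=G_F(p)$ and $V=V(F)$. If $F$ is finite, then $G=\mathbb Z_p$, and a Jordan block of size $4$ has kernel $G_{(4)}$. Assume that $F$ is infinite. By (F2), it suffices to show that every character $\varphi\colon G_{(3)}/G_{(4)}\to\mathbb F_p$ is a linear combination of corner entries of homomorphisms to $\mathbb U_4$.

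Let $\Sigma^*$ be the exterior algebra of $V$ for odd $p$, and the symmetric algebra for $p=2$. By (F2), the dual of $G_{(2)}/G_{(3)}$ is spanned by corners $\psi$ of homomorphisms to $\mathbb U_3$. If the superdiagonal is $(a,b)$, then $a\cup b=0$ and
$$\psi([g,h])=a(g)b(h)-a(h)b(g),\qquad\psi(g^2)=a(g)b(g)\ \text{ if }p=2.$$
Commutators, together with squares if $p=2$, topologically generate $G_{(2)}/G_{(3)}$. So $\psi\mapsto ab$ embeds its dual in $\Sigma^2$.

The pairing $(h,g)\mapsto\varphi([h,g])$ on $G_{(2)}/G_{(3)}\times G/G_{(2)}$ is continuous and bilinear. It thus defines $\tilde z(\varphi)\in\Sigma^2\otimes V$.

*The product of $\tilde z(\varphi)$ in $\Sigma^3$ is zero.* Express it using finitely many independent $e_i\in V$, and take dual elements $g_i\in G$. For distinct $i,j,l$, the coefficient of $e_ie_je_l$ is the cyclic sum of $\varphi([[g_i,g_j],g_l])$. It vanishes by the Hall–Witt identity. For $p=2$, the coefficients of $e_i^2e_j$ and $e_i^3$ are
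$$\varphi([g_i^2,g_j])+\varphi([[g_i,g_j],g_i])\qquad\text{and}\qquad\varphi([g_i^2,g_i]).$$
The first vanishes because $[g^2,h]\equiv[[g,h],g]$ modulo $G_{(4)}$. The second is trivially zero.

By (F1), the image $z(\varphi)$ of $\tilde z(\varphi)$ in $\Lambda^2\otimes V$ now lies in $Z(F)$.

The corner of a homomorphism to $\mathbb U_4$ with superdiagonal $(a,b,c)$ has
$$\tilde z=ab\otimes c-bc\otimes a.$$
By (F3), the superdiagonal $((1-x),(x),(-x))$ occurs for every $x\ne0,1$. Its corner has $z=-\{x\}\otimes(-x)$. By Theorem D, after subtracting such corners we may assume that $z(\varphi)=0$.

This forces $\tilde z(\varphi)=0$. For odd $p$ there is nothing to prove. For $p=2$, choose a basis $(e_i)$ of $V$ that contains $\varepsilon$ if $\varepsilon\ne0$. Then
$$\tilde z(\varphi)=\sum_{e_i\ne\varepsilon}(e_i^2+\varepsilon e_i)\otimes v_i,\qquad\sum_{e_i\neq\varepsilon}(e_i^2+\varepsilon e_i)v_i=0 .$$
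These quadrics form a regular sequence, so they have no linear syzygies. Hence all $v_i=0$.

Thus $\varphi$ kills $[G_{(2)},G]$. If $p\ne3$, then $G_{(3)}=[G_{(2)},G]G_{(4)}$, and so $\varphi=0$.

If $p=3$, then $G_{(3)}=G^3[G_{(2)},G]$. The map $a(g)=\varphi(g^3)$ is a character of $G$, since $(gh)^3\equiv g^3h^3$ modulo $[G_{(2)},G]G_{(4)}$. By (F3), some homomorphism to $\mathbb U_4$ has superdiagonal $(a,a,a)$. Its corner kills $[G_{(2)},G]$ and sends $g^3$ to $a(g)^3=a(g)$. So this corner equals $\varphi$. ∎

## 5. Deforming relations

From now on, $F$ is infinite and contains $\zeta_p$.

Let $R_q$ be the semilocalization of $F[t_0,\dots,t_q]/(\sum t_i-1)$ at the $q+1$ vertices. These rings form a simplicial ring $R_\bullet$. We have $R_0=F$, and $R_1\subset F(t)$ is the semilocal ring at $t=0,1$.

Let $\mathcal X(R)=\{x:x,1-x\in R^\times\}$, and let $\mathcal J(R)$ be the kernel of $\mathbb F_p[\mathcal X(R)]\to L(R)$.

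**Lemma 3.**

(a) *Every element of $Z(F)$ equals $z(1)-z(0)$ for some $z\in Z(R_1)$.*

(b) *Every element of $\mathcal J(F)$ with coefficient sum zero equals $j(1)-j(0)$ for some $j\in\mathcal J(R_1)$.*

*Proof.* Evaluate all functors on $R_\bullet$, and write $\pi_i$ for the homotopy groups of the resulting simplicial vector spaces. Let $n\geq2$.

*First, $\pi_2H^n=0$.* Let $S_1,S_2$ be closed subschemes of $\operatorname{Spec}R_q$. Units lift along surjections of semilocal rings. By (F1), the map $H^{n-1}(S_1)\to H^{n-1}(S_1\cap S_2)$ is therefore onto. The Mayer–Vietoris sequence for a closed cover gives an exact sequence
$$0\to H^n(S_1\cup S_2)\to H^n(S_1)\oplus H^n(S_2)\to H^n(S_1\cap S_2).$$

Suppose that $\alpha\in H^n(R_2)$ vanishes on each edge. By this sequence it vanishes on their union. So $\alpha$ on one face of $\operatorname{Spec}R_3$ glues with $0$ on the union of the other three faces. The glued class is a sum of symbols by (F1), and hence lifts to $H^n(R_3)$. Thus $\alpha$ is a boundary in the normalized complex.

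*Second, $\pi_1\Lambda^n=0$.* The unit $1+t(a-1)$ of $R_1$ joins $1$ to any $a\in F^\times$, so $\pi_0V=0$. By the Künneth formula, $\pi_1V^{\otimes n}=0$. The kernel of $V^{\otimes n}\to\Lambda^n$ is spanned by tensors containing a factor $(a)\otimes(-a)$. Joining $a$ to $1$ shows that $\pi_0$ of this kernel is zero. The claim follows from the long exact sequence.

By (F1), $H^2=\Lambda^2/L$ and $H^3=\Lambda^3/LV$. The two claims give $\pi_1L=\pi_1(LV)=0$.

Since $\pi_0(L\otimes V)=0$, the sequence $0\to Z\to L\otimes V\to LV\to0$ gives $\pi_0Z=0$. This is (a).

Likewise $\pi_0\mathcal J$ embeds in $\pi_0\mathbb F_p[\mathcal X]$. The latter is $\mathbb F_p$, via the coefficient sum, because $x+t(y-x)$ joins any two points of $\mathcal X(F)$. This is (b). ∎

For $a\in F$, the leading Laurent coefficient at $t=a$ defines a retraction $s_a\colon V(F(t))\to V(F)$. It induces a retraction on $\Lambda^*$. This sends $\{x\}$ to $\{x(a)\}$ if $x(a)\ne0,1,\infty$, and to zero otherwise. So $s_a$ preserves $L$, $Z$ and $Y$.

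Let $\mathcal P(F)$ be the quotient of $\mathfrak p(F)/p$ by the relations $[1/x]=[1-x]=-[x]$.

**Lemma 4.** *The map $\mathcal P(F)\to L(F)$, $[x]\mapsto\{x\}$, is an isomorphism.*

*Proof.* It is onto by definition.

*Its kernel comes from $B(F)$.* Let $z\in\mathfrak p(F)$ map to zero in $L(F)$. We have $\delta([a]+[1/a])=a\otimes(-a)$. After changing $z$ by such elements, we may therefore assume that $\delta z=pv$. The image of $v$ in $K_2(F)$ is killed by $p$, so $v=\zeta_p\otimes c+\delta z'$ by (F4). Then $z-pz'\in B(F)$, as claimed.

Apply this to $F(t)$. Since $B(F(t))=B(F)$, the kernel of $\mathcal P(F(t))\to L(F(t))$ comes from $\mathcal P(F)$.

*Specialization is defined on $\mathcal P$.* For $a\in F$, send $[x]$ to $[x(a)]$, with $[0]=[1]=[\infty]=0$. Only the five-term relation needs checking. In $\mathcal P$, the class of a cross-ratio is skew-symmetric in its four points. A five-term relation is the alternating sum of the cross-ratios of five points.

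If all five cross-ratios degenerate, there is nothing to prove. Otherwise, after a projective transformation, four of the points have distinct specializations. If the fifth differs from them, we obtain a five-term relation. If it meets one of them, three terms vanish and the other two cancel.

Now take an element of $\mathcal J(F)$. A five-term relation has coefficient sum $1$, so after subtracting a multiple of one, Lemma 3(b) writes the element as $j(1)-j(0)$. The class of $j$ in $\mathcal P(F(t))$ comes from $\mathcal P(F)$. Its two specializations therefore agree, and the given element is zero in $\mathcal P(F)$. ∎

## 6. Syzygies over a rational function field

**Proposition 5.** $Z(F(t))=Z(F)+Y(F(t))$.

This implies Theorem D. By Lemma 3(a), every element of $Z(F)$ lies in $(s_1-s_0)Z(F(t))$. The map $s_1-s_0$ kills $Z(F)$ and sends $Y(F(t))$ into $Y(F)$.

In the rest of the paper, $V,L,Z,Y$ refer to $F(t)$.

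### 6.1. A four-point identity

For distinct $x_0,\dots,x_3\in F(t)$, with indices modulo $4$, put $r_i=(x_{i+2}-x_{i+1})/(x_i-x_{i+1})$. We claim that
$$\sum_i\{r_i\}\otimes(r_{i+2})\in Y.\tag{3}$$

By an affine change we may take the points to be $(\xi,\eta,0,1)$. Then
$$r_0=\frac\eta{\eta-\xi},\qquad r_1=\frac1\eta,\qquad r_2=1-\xi,\qquad r_3=\frac{\eta-\xi}{1-\xi}.\tag{4}$$
Put $r=r_1r_3=(r_0r_2)^{-1}$, so that $1-r=\xi(1-\eta)/(\eta(1-\xi))$. The five-term relation gives
$$\{r_1\}+\{r_3\}-\{r_0\}-\{r_2\}=-\{\eta\}+\Big\{\frac{1-\xi}{1-\eta}\Big\}+\Big\{\frac\eta\xi\Big\}+\{\xi\}=\Big\{\frac1{1-r}\Big\}=\{r\}.$$
Since $(r_{i+2})=(-r_ir_{i+2})-(-r_i)$, the sum in (3) equals $\{r\}\otimes(-r)-\sum_i\{r_i\}\otimes(-r_i)$. This proves (3).

Put $\lambda(A,B)=\{A/(A-B)\}=-\lambda(B,A)$. Applying (3) to $(0,A,B,C)$, with $\nu=(C-B)/(A-B)$, gives
$$\lambda(A,B)\otimes\Big(\frac C{C-B}\Big)+\lambda(C,B)\otimes\Big(\frac A{A-B}\Big)\equiv\{\nu\}\otimes\Big(\frac AC\Big)+\lambda(C,A)\otimes(\nu)\pmod Y.\tag{5}$$

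### 6.2. The degree filtration

Let $V_d\subset V$ be spanned by the nonzero polynomials of degree at most $d$. Let $\Lambda^*V_d$ be the subalgebra that it generates, and put $L_d=L\cap\Lambda^2V_d$. Specialization shows that $L_0=L(F)$.

Fix $d\ge1$, and write $V'=V_{d-1}$ and $L'=L_{d-1}$. Let $\Gamma\subset F(t)^\times$ be generated by the nonzero polynomials of degree less than $d$, so that $V'=\Gamma/\Gamma^p$.

The letters $A,B,C$ denote monic polynomials of degree $d$. The letters $P,Q,S$ denote irreducible ones, on which we fix a total order. The algebra $\Lambda^*V_d$ is free over $\Lambda^*V'$, with basis the ordered products of distinct classes $(P)$.

For each $P$, put $E_P=F[t]/P$ and $N_P=\ker(V'\to V(E_P))$. A bar denotes reduction modulo $P$.

**Lemma 6.** *$N_P$ is spanned by the classes $u_B=(B/(B-P))$ with $B$ reducible.*

*Proof.* Let $\Gamma_0$ be generated by these fractions. It suffices to show that the surjection $\Gamma/\Gamma_0\to E_P^\times$ is injective.

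For $x\in E_P^\times$, let $\sigma(x)\in\Gamma/\Gamma_0$ be the class of its representative of degree less than $d$. These classes generate $\Gamma/\Gamma_0$, so it suffices to show that $\sigma$ is multiplicative.

Suppose that $\deg f,\deg g<d$ and $\deg fg\le d$. Then $\sigma(\bar f\bar g)=\sigma(\bar f)\sigma(\bar g)$. This is clear if $\deg fg<d$. Otherwise $fg=cB$ with $c\in F^\times$ and $B$ reducible, and the representative of $\bar f\bar g$ is $c(B-P)$.

We prove $\sigma(\bar gx)=\sigma(\bar g)\sigma(x)$ for all $x$ by induction on $e=\deg g<d$. The case $e=0$ is clear. For $e\ge1$, choose $h\ne0$ of degree less than $e$ such that $\bar hx=\bar f$ with $\deg f\le d-e$. This is possible because it imposes $e-1$ linear conditions on $e$ coefficients. Using the induction hypothesis for $h$,
$$\sigma(\bar h)\sigma(\bar gx)=\sigma(\bar g\bar f)=\sigma(\bar g)\sigma(\bar f)=\sigma(\bar g)\sigma(\bar h)\sigma(x).\qquad∎$$

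Put $M_P=L\cap(\Lambda^2V'+(P)V')$. For $l=l'+(P)u\in M_P$, define $\iota(l)=u$. The tame symbol at $P$ shows that $u\in N_P$. Since $\iota\lambda(B,P)=-u_B$ for reducible $B$, Lemma 6 gives an isomorphism
$$\iota\colon M_P/L'\xrightarrow{\ \sim\ }N_P.\tag{6}$$

Given an element of $L_d$, remove its $(P)(Q)$-terms by subtracting multiples of the $\lambda(P,Q)$. The coefficient of each $(P)$ then lies in $N_P$, by the tame symbol. Hence
$$L_d=L'+\sum_PM_P+\sum_{P<Q}\mathbb F_p\,\lambda(P,Q).\tag{7}$$
In particular, $L_d$ is spanned by $L'$ and the $\lambda(A,B)$.

Let $\operatorname{ht}\xi$ be the larger of the degrees of the numerator and denominator of $\xi$ in lowest terms. By induction on $d$, the space $L_d$ is spanned by the $\{\xi\}$ with $\operatorname{ht}\xi\le d$.

**Lemma 7.** *If $l\in L'$ reduces to zero in $\Lambda^2(E_P)$, then $l\otimes(P)\in Y+M_P\otimes V'$.*

*Proof.* Let $H$ be the space of those $l\in L'$ that satisfy the conclusion. Call $\xi$ *small* if $\xi,1-\xi\in\Gamma$. Every $\xi\neq0,1$ of height less than $d$ is small. We claim that for small $\xi,\eta$,
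$$\bar\xi=\bar\eta\ \text{ and }\ \operatorname{ht}\xi+\operatorname{ht}\eta<2d\quad\Longrightarrow\quad\{\xi\}-\{\eta\}\in H.\tag{8}$$

We may assume $\xi\ne\eta$. The numerator of $\xi-\eta$ is divisible by $P$ and has degree less than $2d$, so $\xi-\eta\in P\Gamma$. In the notation (4), we then have $\{r_0\},\{r_3\}\in M_P$ and $\{r_1\},\{r_2\}\in L'$. Modulo $V'$, the classes $(r_0),(r_1),(r_2),(r_3)$ are $-(P),0,0,(P)$. So, modulo $M_P\otimes V'$, the sum in (3) is
$$(\{r_1\}-\{r_2\})\otimes(P)=(\{\xi\}-\{\eta\})\otimes(P).$$
This proves (8).

For $x\in E_P\setminus\{0,1\}$, define $\tau(x)=\{\xi\}\in L'/H$, where $\xi$ is any lift of height less than $d$. This is well defined by (8), and $\tau(1/x)=\tau(1-x)=-\tau(x)$.

Counting coefficients in $\bar f_1=x\bar f_0$ gives a lift of height at most $d/2$. By (8), therefore, $\tau(\bar\eta)=\{\eta\}$ for every small $\eta$ of height less than $3d/2$.

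Let $x\ne y$ lie in $E_P\setminus\{0,1\}$. Since $3(\lfloor2d/3\rfloor+1)>2d$, there is a nonzero triple $(f_0,f_1,f_2)$ of polynomials of degree at most $2d/3$ with $\bar f_1=x\bar f_0$ and $\bar f_2=y\bar f_0$. The $f_i$ and their differences are nonzero and lie in $\Gamma$. The five-term relation for $f_1/f_0$ and $f_2/f_0$ has arguments
$$\frac{f_1}{f_0},\quad\frac{f_2}{f_0},\quad\frac{f_2}{f_1},\quad\frac{f_2(f_0-f_1)}{f_1(f_0-f_2)},\quad\frac{f_0-f_1}{f_0-f_2}.$$
All are small, of height at most $4d/3<3d/2$. So $\tau$ satisfies the five-term relation for $x,y$.

By Lemma 4 for the field $E_P$, the function $\tau$ defines a linear map $L(E_P)\to L'/H$. The composite $L'\to L(E_P)\to L'/H$ is the projection, because $L'$ is spanned by the $\{\xi\}$ with $\operatorname{ht}\xi<d$. Hence the kernel of reduction lies in $H$. ∎

### 6.3. Proof of Proposition 5

Let $z\in Z\cap(L_d\otimes V_d)$ with $d\geq1$. We show that $z\in Y+L'\otimes V'$. Since $Y\subset Z$, descending induction on $d$ then proves the proposition.

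**Step 1: three irreducible factors of degree $d$.** Put $W=L_d\otimes V'+L'\otimes V_d$, and consider $\lambda(A,B)\otimes(C)$ modulo $W+Y$.

- It vanishes if $C$ is reducible.
- It vanishes if $C=A$ or $C=B$, because $\lambda(A,B)\otimes(-A/(A-B))\in Y$.
- For distinct $A,B,C$ it is skew-symmetric in all three, by (5) and $\lambda(B,A)=-\lambda(A,B)$.

So, modulo $Y$, the element $z$ is an element of $W$ plus a combination of the $\lambda(P,Q)\otimes(S)$ with $P<Q<S$. Its product in $\Lambda^3$ is zero. The coefficients of $(P)(Q)(S)$ show that this combination is zero. We may thus assume that $z\in W$.

**Step 2: two such factors.** By (7), we can write
$$z=\sum_{P<Q}\lambda(P,Q)\otimes v_{PQ}+\sum_P\big(l_P\otimes(P)+z_P\big)+z',$$
where $v_{PQ}\in V'$, $l_P\in L'$, $z_P\in M_P\otimes V'$ and $z'\in L'\otimes V'$. The coefficients of $(P)(Q)$ in the product give $v_{PQ}=0$.

**Step 3: one such factor.** Let $\mathrm m\colon V'\otimes V'\to\Lambda^2V'$ be multiplication. The coefficient of $(P)$ gives
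$$l_P+\mathrm m\big((\iota\otimes1)z_P\big)=0.$$
Since $\iota$ takes values in $N_P$, the element $l_P$ reduces to zero in $\Lambda^2(E_P)$. By Lemma 7, we can absorb $l_P\otimes(P)$ into $z_P$ modulo $Y$. We may therefore assume that $l_P=0$, and then
$$(\iota\otimes1)z_P\in(N_P\otimes V')\cap\ker\mathrm m.$$

This intersection is spanned by the tensors $u\otimes(u+\varepsilon)$ with $u\in N_P$. To see this, choose a basis $(e_i)$ of $V'$ that contains a basis of $N_P$, and that contains $\varepsilon$ if $\varepsilon\ne0$. The kernel of $\mathrm m$ is spanned by
$$e_i\otimes e_j+e_j\otimes e_i\quad(i<j),\qquad e_i\otimes(e_i+\varepsilon)\quad(e_i\ne\varepsilon).$$
Those generators for which $e_i$ or $e_j$ lies outside $N_P$ have linearly independent images in $(V'/N_P)\otimes V'$. The remaining generators lie in the stated span.

By Lemma 6, the intersection is therefore spanned by the tensors
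$$u_A\otimes(u_A+\varepsilon),\qquad u_A\otimes u_C+u_C\otimes u_A,$$
with $A\ne C$ reducible. Up to sign, these are the images under $\iota\otimes1$ of
$$\lambda(A,P)\otimes(u_A+\varepsilon),\qquad\lambda(A,P)\otimes u_C+\lambda(C,P)\otimes u_A.$$
The first lies in $Y$ by definition. The second lies in $Y+L'\otimes V'$, by (5) with $B=P$. By (6), the kernel of $\iota\otimes1$ is $L'\otimes V'$. Hence $z_P\in Y+L'\otimes V'$ for every $P$.

This proves Proposition 5, and with it Theorems D and A. ∎
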